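\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teor}{Theorem}
\newtheorem{lema}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{coro}[teor]{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{nota}{Remark}
\newcommand{\re}{\mathbb R}
\newcommand{\p}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\oM}{\overline M}
\newcommand{\og}{\overline g}
\newcommand{\oN}{\overline\nabla}
\newcommand{\oRic}{\overline{Ric}}
\newcommand{\tg}{\widehat g}
\newcommand{\tN}{\widehat\nabla}
\newcommand{\tD}{\widehat\Delta}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\heat}{\Big(\frac{d}{dt}-\Delta\Big)}

\begin{document}

\title{Volume growth and the mean curvature flow of graphs\\ in warped products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V(R)$ be the integral of a positive smooth function $\p$ over the ball of radius $R$ of a complete Riemannian manifold $M$. We prove that, if $\int^\infty R\,dR/\log(2+V(R))=\infty$, then every continuous graph over $M$ in $M\times_\p\re$ has a smooth graphical mean curvature flow for all positive time. No pole and no curvature bound are needed. The condition is optimal: within every growth bound that violates it, there is a smooth graph with no graphical flow even for a short time. We also show that the flow of an entire graph is not unique in general, even in $\re^3$.
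\end{abstract}

\section{Introduction}

Hypersurfaces $M_t$ of a Riemannian manifold $(\oM,\og)$ move by mean curvature flow (MCF) when their normal velocity is the mean curvature vector $\vec H=HN$. Here $N$ is a unit normal, $A=-\oN N$ and $H=\tr A$. Our ambient space is the warped product $\oM=M\times_\p\re$, with metric $\og=\tg+\p^2ds^2$, where $(M,\tg)$ is a complete connected manifold of dimension $n\ge1$ and $\p:M\to\,]0,\infty[$ is smooth. The $M_t$ will be the graphs $s=u(x,t)$ of functions defined on all of $M$.

For $M=\re^n$ and $\p=1$, Ecker and Huisken \cite{EH} proved:

\medskip
(A) Every locally Lipschitz graph, however fast it grows, is the initial condition of a graphical MCF which is smooth for all $t>0$.
\medskip

Unterberger \cite{Un} obtained (A) for equidistant graphs in hyperbolic space. Borisenko and Miquel \cite{BM} obtained it in $M\times_\p\re$ when $M$ is compact or has a pole, assuming bounds on the curvature of $M$, on all its derivatives and on all the quotients $|\tN^m\p|/\p$. The most general statement we know is the recent one of de Oliveira, de Lira and Soares \cite{OLS}, who also allow a constant forcing term. They assume a pole, radial comparison conditions on the curvature and on $\p$, and a constant lower bound for the Ricci curvature $\oRic$ of $\oM$.

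One would like (A) to hold for every complete $M$ and every $\p$. We shall see that this is false, and we determine exactly which volume growth guarantees it. Fix $o\in M$, let $B_R$ be the open ball of radius $R$ about $o$, and consider the condition
\begin{equation}\label{V}
\int_1^\infty\frac{R\,dR}{\log(2+V(R))}=\infty,\qquad\text{where}\quad V(R)=\int_{B_R}\p\,dx .
\end{equation}
We prove:

\medskip
(A$'$) If \eqref{V} holds, then (A) holds, for all continuous graphs (Theorem \ref{main}).

\medskip
(B) If the integral in \eqref{V} converges for a nondecreasing function $\mathcal V$, then there is an ambient space with $V\le\mathcal V$ at infinity in which some smooth graph has no graphical MCF on any time interval (Theorem \ref{sharp}).
\medskip

Condition \eqref{V} holds, for instance, if $V(R)\le e^{CR^2\log R}$ for large $R$. It involves no derivative of $\tg$ or $\p$ and no topological restriction. It follows from a lower bound for $\oRic$, even from one that tends to $-\infty$ quadratically (Corollary \ref{ricci}). So (A$'$) contains all the existence theorems for MCF quoted above. For rotationally symmetric spaces we also give a necessary and sufficient condition for (A) (Theorem \ref{model}). We have no such characterization for an arbitrary individual space, and we do not study the limit $t\to\infty$.

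It is natural to ask next whether the solution is unique. Ilmanen \cite[Remark 3.6]{Il} observed that, without a lower curvature bound, a flow can arrive from infinity in finite time. Peachey \cite{Pe} pointed out the analogy with stochastic incompleteness and used the phenomenon to disprove uniqueness in $\re\times_\p\re$ for a rapidly growing $\p$. The same phenomenon is behind (B). It does not occur in Euclidean space. There uniqueness is known for $n=1$, for radial graphs, for graphs convex at infinity, and for proper graphs under a lower bound on the second fundamental form (see \cite{BCL,DS} and their references). To our knowledge the general case, studied in \cite{BBL} and recorded as open in \cite{DS}, has remained unsettled. The answer is negative:

\medskip
(C) For every $n\ge2$ there is a real analytic function on $\re^n$, of at most linear growth, which is the initial condition of two different smooth entire graphical flows (Theorem \ref{nonu}).
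\medskip

The main point in (A$'$) is a local height estimate. With no curvature hypothesis we cannot build barriers from the distance function. We use instead a solution that is pushed upwards far away, as strongly as we please. It is mean convex, and this bounds its area in terms of $V$. An adaptation of Grigor'yan's proof that the analogue of \eqref{V} implies stochastic completeness \cite[\S9]{Gr} shows that very little of this area reaches a given compact set at great height. A clearing out argument, in the manner of Brakke \cite{Br}, then shows that none does. For (C) we construct an explicit subsolution.

Sections \ref{prel} and \ref{geo} fix the notation and prove two local lemmas, and section \ref{grad} gives the gradient estimates; the arguments in these sections are known ones, adapted to our setting. Section \ref{height} contains the height estimate. We prove (A$'$) in section \ref{LTE}, (B) in section \ref{NE} and (C) in section \ref{NU}.

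\section{Preliminaries}\label{prel}

The symbols $\oN$, $\tN$ and $\nabla$ stand for the connections and gradients of $\oM$, $M$ and $M_t$, and $\tD$, $\Delta$ for the Laplacians of $M$ and $M_t$. We write $dx$ and $d\mu_t$ for the measures of $M$ and $M_t$, and regard $\mu_t$ also as a measure on $M$. The distance to $o$ in $M$ is $r$.

We shall meet equations that, in local coordinates, read $u_t=a^{ij}(x,Du)u_{ij}+b(x,Du)$, with smooth coefficients and $(a^{ij})$ positive definite. We use the following standard facts about them.

\begin{lema}[cf. {\cite[Chapters IV and VI]{LSU}, \cite[Chapter XII]{Li}}]\label{pde}
On a compact manifold without boundary, a smooth initial value has a smooth solution for a short time. Bounds on $u$ and $Du$ in a cylinder give bounds on all derivatives of a smooth solution in any interior cylinder. If $u$ is smooth up to $t=0$, these bounds hold up to $t=0$, with constants that depend also on the derivatives of the initial value.
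\end{lema}

If $u$ is a subsolution, $z$ is a supersolution and $\eps>0$, then $u-z-\eps t$ cannot attain its maximum at a spatially interior point with $t>0$, because there $Du=Dz$ and $D^2u\le D^2z$. We refer to this as the \emph{comparison principle}. We only apply it on relatively compact sets.

\section{The geometric setting}\label{geo}

\subsection{Graphs and their evolution}

Let $e_0=\partial_s/\p$. For the graph of $u$ one has (cf. \cite{BM})
\begin{equation}\label{graph}
v=\sqrt{1+\p^2|\tN u|^2},\quad N=\frac{e_0-\p\tN u}{v},\quad d\mu=v\,dx,\quad
\p H=\widehat{\operatorname{div}}\,\frac{\p^2\tN u}{v}.
\end{equation}
The graphs of $u(\cdot,t)$ move by MCF if and only if
\begin{equation}\label{mcf}
u_t=Qu:=\frac{vH}{\p}=\tD u-\frac{\p^2}{v^2}\tN^2u(\tN u,\tN u)+\Big(1+\frac1{v^2}\Big)\langle\tN\log\p,\tN u\rangle .
\end{equation}
A \emph{solution} on $U\times[0,T]$, with $U\subset M$ open, is a continuous function which is smooth and satisfies \eqref{mcf} for $t>0$. If $u$ is a solution, so are $-u$ and $u+c$.

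Let $d/dt$ be the derivative along the normal trajectories. Under MCF, a smooth function $\psi$ on $\oM\times\re$ satisfies
\begin{equation}\label{amb}
\heat\psi=\psi_t-\tr_{M_t}\oN^2\psi .
\end{equation}
Put $\Theta=\langle N,\partial_s\rangle=\p/v$. Since $\partial_s$ is a Killing field,
$$\Delta\Theta=-\langle\nabla H,\partial_s\rangle-(|A|^2+\oRic(N,N))\Theta .$$
If $u_t=Qu+f$ with $f\in C^\infty(M)$, the normal speed is $H+f\Theta$, and so $d\Theta/dt=-\langle\nabla(H+f\Theta),\partial_s\rangle$. Hence
\begin{equation}\label{theta}
\heat\Theta=\big(|A|^2+\oRic(N,N)-\langle\nabla f,\partial_s\rangle\big)\Theta-f\langle\nabla\Theta,\partial_s\rangle .
\end{equation}

\subsection{Two local lemmas}

Let $U\subset M$ be open and $K\subset U$ compact. For $p\in K\times\re$, let $d$ be the $\og$-distance to $p$. Vertical translations are isometries, so there are $r_0,c_0>0$, independent of $p$, such that the closed ball $\{d\le r_0\}$ lies in $U\times\,]s(p)-1,s(p)+1[$, $d^2$ is smooth on it, and there
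\begin{equation}\label{hess}
(2-c_0d^2)\,\og\le\oN^2d^2\le3\og .
\end{equation}

\begin{lema}\label{balls}
For each $\eps>0$ there is $t_*=t_*(K,U,\eps)>0$ such that every solution on $U\times[0,T]$ with $u(\cdot,0)\le a$ satisfies $u\le a+\eps$ on $K\times[0,\min\{t_*,T\}]$.
\end{lema}

\begin{proof}
Choose $r_1\le r_0$ so that, for all $x\in K$, the closed ball of radius $r_1$ about $p=(x,a+\eps)$ lies in $\{s>a\}$. It does not meet $M_0$. On the part of $M_t$ inside it, $(\frac d{dt}-\Delta)(d^2+4nt)>0$ by \eqref{amb} and \eqref{hess}. The maximum principle gives $d^2+4nt\ge r_1^2$ there. Thus $u(x,t)\ne a+\eps$ for $t<r_1^2/4n$.
\end{proof}

The next lemma is a consequence of Huisken's monotonicity formula \cite{Hu}, localized as in \cite{Ec}.

\begin{lema}\label{density}
There are $\tau_0,c>0$, depending on $K$ and $U$, with the following property. If $u$ is a smooth solution on $U\times[t_1,t_0]$, $0<t_0-t_1\le\tau_0$ and $x_0\in K$, then
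$$\mu_{t_1}\big(\{x\in U:\ |u(x,t_1)-u(x_0,t_0)|<1\}\big)\ge c\,(t_0-t_1)^{n/2}.$$
\end{lema}

\begin{proof}
Take $p=(x_0,u(x_0,t_0))$, $\kappa=nc_0$, $\tau_0=r_0^2/6n$, and
$$\sigma=\frac{e^{\kappa(t_0-t)}-1}{\kappa},\qquad \Phi=(4\pi\sigma)^{-n/2}e^{-d^2/4\sigma},\qquad \eta=\big(r_0^2-d^2-3n(t-t_1)\big)_+^3 .$$
By \eqref{amb} and \eqref{hess}, $(\frac d{dt}-\Delta)\eta\le0$. On the support of $\eta$,
\begin{align*}
\Big(\frac d{dt}+\Delta-H^2\Big)\Phi&=\Phi_t+\tr_{M_t}\oN^2\Phi+2H\langle\oN\Phi,N\rangle-H^2\Phi\\
&\le\Phi\big(\partial_t\log\Phi+\tr_{M_t}\oN^2\log\Phi+|\oN\log\Phi|^2\big)\\
&\le\Phi\Big((1+\kappa\sigma)\Big(\frac n{2\sigma}-\frac{d^2}{4\sigma^2}\Big)-\frac n{2\sigma}+\frac{\kappa d^2}{4\sigma}+\frac{d^2}{4\sigma^2}\Big)=\frac{n\kappa}2\Phi .
\end{align*}
Therefore $e^{-n\kappa t/2}\int\eta\Phi\,d\mu_t$ does not increase. As $t\to t_0$, the integral tends to $\eta(p,t_0)\ge r_0^6/8$. At $t=t_1$ the integrand is at most $r_0^6(4\pi(t_0-t_1))^{-n/2}$, and it vanishes outside the set in the statement.
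\end{proof}

\section{The gradient estimates}\label{grad}

For $f=0$, the existence part of the following lemma is the compact case of \cite{BM}.

\begin{lema}\label{closed}
Let $M$ be compact and $f,u_0\in C^\infty(M)$. Then $u_t=Qu+f$, $u(\cdot,0)=u_0$, has a smooth solution on $M\times[0,\infty[$. If $u_0=0$ and $f\ge0$, then $u_t\ge0$.
\end{lema}

\begin{proof}
While the solution exists, the maximum principle gives $|u|\le\max|u_0|+t\max|f|$ and, by \eqref{theta}, $\Theta\ge e^{-Ct}\min_{M_0}\Theta$. By Lemma \ref{pde} the solution continues for all time. The function $u_t$ solves a linear homogeneous parabolic equation, and its initial value is $f$ when $u_0=0$.
\end{proof}

The interior estimate is obtained by Korevaar's method \cite{Ko}, used for MCF in \cite{ES} and for Killing graphs in \cite{OLS}.

\begin{lema}\label{interior}
Let $U$ be open, $K\subset U$ compact and $0<t_0\le T$. A solution on $U\times[0,T]$ with $|u|\le m$ satisfies $|\tN u|\le C(K,U,m,t_0,T)$ on $K\times[t_0,T]$. If, in addition, $u$ is smooth up to $t=0$ and $|\tN u(\cdot,0)|\le m$, then $|\tN u|\le C(K,U,m,T)$ on $K\times[0,T]$.
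\end{lema}

\begin{proof}
Subtracting a constant, assume $-2m-1\le u\le-1$. Take $\eta\in C_c^\infty(U)$ with $0\le\eta\le1$ and $\eta=1$ on $K$. Put
$$\psi=s+(2m+2)\,\eta\,t/t_0,\qquad \phi=e^{k\psi}-1,\qquad W=1/\Theta .$$
On the graphs, $\psi\le-1$ at $t=0$ and where $\eta=0$, while $\psi\ge1$ over $K\times[t_0,T]$. So $\phi W$ attains a positive maximum, at a positive time and over the support of $\eta$. Over that support there is a constant $C_1$, independent of $u$ and $k$, which bounds $\p$, $1/\p$, $|\oRic|$, $|\psi|$, $|\oN\psi|$ and $(\frac d{dt}-\Delta)\psi$. By \eqref{theta}, $(\frac d{dt}-\Delta)W\le C_1W-2|\nabla W|^2/W$. At the maximum point $\nabla(\phi W)=0$, whence
$$0\le\frac1W\heat(\phi W)\le\heat\phi+C_1\phi\le e^{k\psi}\big(kC_1-k^2|\nabla\psi|^2+C_1\big).$$
Fix $k$ so large that this forces $|\nabla\psi|\le1/(2C_1)$. Since
$$|\nabla\psi|\ge\langle\nabla\psi,e_0\rangle=\frac1\p-\frac{\langle\oN\psi,N\rangle}{v}\ge\frac1{C_1}-\frac{C_1}v,$$
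we get $v\le2C_1^2$ at that point. This bounds $\max\phi W$, and hence $v$ on $K\times[t_0,T]$.

For the second claim use $\psi=s+(2m+2)\eta$. The maximum may now occur at $t=0$, where it is bounded by hypothesis.
\end{proof}

\section{The height estimate}\label{height}

\begin{defi}
We say that $\oM$ has the \emph{local height estimate} if, for every compact $K\subset M$ and every $T>0$, there are a relatively compact open set $U\supset K$ and a constant $C$ such that every solution on $U\times[0,T]$ with $u(\cdot,0)\le0$ satisfies $u\le C$ on $K\times[0,T]$.
\end{defi}

Nothing is assumed here about $u$ near $\partial U$ for $t>0$.

Any ball of $M$ can be regarded as an open subset of a compact manifold $M'$ without boundary: double a smooth compact domain containing its closure in the interior, and extend $\tg$ and $\p$ from the ball by a partition of unity. This allows us to use Lemma \ref{closed}.

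\begin{teor}\label{hest}
If \eqref{V} holds, then $\oM$ has the local height estimate.
\end{teor}

\begin{proof}
If $M$ is compact, take $U=M$ and $C=0$. Assume it is not.

{\bf Choice of the constants and of the barrier.} Fix $\rho_*\ge1$ with $K\subset B_{\rho_*}$. Let $\tau_0,c$ be given by Lemma \ref{density} for $K\subset B_{\rho_*}$, and put $c_1=c\int_0^{\tau_0}\tau^{n/2}d\tau$. Choose $\rho_0\ge\rho_*$ with
\begin{equation}\label{rho0}
\rho_0^2>12\,T^2/c_1,
\end{equation}
and define
$$\rho_k=4^k\rho_0,\qquad\delta_k=\frac{\rho_k^2}{4\log(2+V(8\rho_k))}.$$
The part of the integral \eqref{V} between $8\rho_k$ and $8\rho_{k+1}$ is at most $1920\,\delta_k$. So there is $m$ with $\delta_0+\dots+\delta_m\ge T$. Put $R=8\rho_m+2$ and $U=B_{R+1}$, and take $L\ge4$ such that
\begin{equation}\label{L}
L^2\p^2\ge40R^2(1+V(R))\quad\text{on }B_R .
\end{equation}
We shall prove the estimate with $C=3L+1$.

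Regard $B_{R+2}$ as a subset of a compact $M'$. Take a smooth $f\ge0$ on $M'$ with $f=0$ on $B_{R-2}$ and $f=1$ on $B_{R+1}\setminus B_{R-1}$. For $\Lambda>0$, let $z$ solve
$$z_t=Qz+\Lambda f,\qquad z(\cdot,0)=0$$
on $M'$. By Lemma \ref{closed}, $z_t\ge0$ and $z\ge0$. Over $B_{R-2}$ the graph of $z$ moves by MCF and has $H\ge0$. In the next three steps $v$, $H$ and $\mu_t$ refer to this graph, and we show that
\begin{equation}\label{zbound}
z<3L\quad\text{on }K\times[0,T],\quad\text{for every }\Lambda .
\end{equation}

{\bf The area is bounded by the volume.} Let $1\le\rho\le4\rho_m$ and $\eta=\min\{1,(2-r/\rho)_+\}$. Multiply $\widehat{\operatorname{div}}(\p^2\tN z/v)\ge0$ by $\eta\min\{z,4L\}$ and integrate by parts. As $\p|\tN z|\le v$, we obtain
$$\int_{\{z<4L\}}\eta\,\frac{\p^2|\tN z|^2}{v}\,dx\le4L\int\p\,|\tN\eta|\,dx\le4L\,V(2\rho).$$
Now $v=\p^2|\tN z|^2/v+1/v$, and $1/v\le1\le L\p$ by \eqref{L}. Hence
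\begin{equation}\label{area}
\mu_t\big(B_\rho\cap\{z<4L\}\big)\le5L\,V(2\rho).
\end{equation}

{\bf Little area reaches $B_{\rho_0}$.} Take a smooth $\chi:\re\to[0,1]$, supported in $]1,4[$, with $\chi=1$ on $[2,3]$ and $|\chi'|\le2$. Define
$$E(\rho,t)=\frac1L\int_{B_\rho}\chi(z/L)^2\,d\mu_t .$$
Let $k\le m$ and $0\le a\le b\le a+\delta_k$. For $t\in[a,b]$ put
$$\xi=\frac{(r-\rho_k)_+^2}{4(b+\delta_k-t)},\qquad\eta=\min\Big\{1,\Big(2-\frac r{2\rho_k}\Big)_+\Big\},\qquad\zeta=\eta\,e^{-\xi}\chi(s/L).$$
The first variation of area gives
\begin{equation}\label{brakke}
\frac d{dt}\int\zeta^2d\mu_t=\int\big(2\zeta\zeta_t+2\zeta H\langle\oN\zeta,N\rangle-H^2\zeta^2\big)d\mu_t\le\int\big(2\zeta\zeta_t+|\oN\zeta|^2\big)d\mu_t .
\end{equation}
It is enough here that $r$ is Lipschitz, since the identity follows from \eqref{graph} and \eqref{mcf} by one integration by parts on $M$.

We have $\xi_t=|\tN\xi|^2$ almost everywhere. Where $\tN\eta\ne0$ we have $r\ge2\rho_k$, and so $2\xi\ge\rho_k^2/4\delta_k=\log(2+V(8\rho_k))$. Therefore
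\begin{align*}
2\zeta\zeta_t+|\oN\zeta|^2&\le2\chi^2e^{-2\xi}\big(\eta^2(|\tN\xi|^2-\xi_t)+|\tN\eta|^2\big)+\frac4{L^2\p^2}\\
&\le\frac1{2\rho_k^2(2+V(8\rho_k))}+\frac4{L^2\p^2}.
\end{align*}
The last integrand in \eqref{brakke} vanishes almost everywhere outside $B_{4\rho_k}\cap\{z<4L\}$. By \eqref{area} and \eqref{L},
$$\frac1L\frac d{dt}\int\zeta^2d\mu_t\le\frac5{2\rho_k^2}+\frac1{2R^2}\le\frac3{\rho_0^2}.$$
Since $\eta e^{-\xi}$ equals $1$ on $B_{\rho_k}$, is at most $1$, and vanishes outside $B_{\rho_{k+1}}$, it follows that
$$E(\rho_k,b)\le E(\rho_{k+1},a)+3(b-a)/\rho_0^2 .$$
Start from any $t\le T$ and apply this for $k=0,1,\dots$, going back each time by $\delta_k$, or to time $0$ if that is nearer. Time $0$ is reached with $k\le m$, and there $E=0$. Thus
\begin{equation}\label{small}
E(\rho_0,t)\le3T/\rho_0^2\qquad\text{for }0\le t\le T .
\end{equation}

{\bf Clearing out.} Suppose that $z(x_0,T)\ge3L$ for some $x_0\in K$. For each $s\in[2L+1,3L-1]$ there is $t_s\in\,]0,T]$ with $z(x_0,t_s)=s$. We have $t_s>\tau_0$, since otherwise Lemma \ref{density} with $t_1=0$ would contradict $z(\cdot,0)=0$. Applying that lemma for all $t_1\in[t_s-\tau_0,t_s[$, we get
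$$\int_0^T\mu_t\big(B_{\rho_0}\cap\{|z-s|<1\}\big)\,dt\ge c_1 .$$
Integrate in $s$ and use Fubini's theorem and \eqref{small}:
$$(L-2)\,c_1\le2L\int_0^TE(\rho_0,t)\,dt\le6LT^2/\rho_0^2 .$$
As $L\ge4$, this contradicts \eqref{rho0}. Since $z_t\ge0$, \eqref{zbound} is proved.

{\bf Comparison.} Let $u$ be a solution on $U\times[0,T]$ with $u(\cdot,0)\le0$. On $B_{R+1}\setminus\overline B_{R-1}$, the function $\Lambda t-z$ is a solution with initial value $0$. By Lemma \ref{balls} there is $t_*\in\,]0,T]$, independent of $\Lambda$, such that $u\le1$ and $z\ge\Lambda t-1$ on $\partial B_R\times[0,t_*]$. By monotonicity, $z\ge\Lambda t_*-1$ on $\partial B_R\times[t_*,T]$. Choose $\Lambda$ with $\Lambda t_*\ge\max_{\partial B_R\times[0,T]}u$. Then $u\le z+1$ on $\partial B_R\times[0,T]$ and at $t=0$. Since $z$ is a supersolution, $u\le z+1$ on $B_R\times[0,T]$, and \eqref{zbound} finishes the proof.
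\end{proof}

\section{Long time existence}\label{LTE}

\begin{prop}\label{compact}
Assume that $\oM$ has the local height estimate.

(a) Let $u^j$ be solutions on $B_j\times[0,\infty[$ whose initial values converge locally uniformly to $u_0$. Then a subsequence converges, locally smoothly for $t>0$, to a solution $u$ on $M\times[0,\infty[$ with $u(\cdot,0)=u_0$. If the $u^j$ are smooth up to $t=0$ and their initial values converge locally smoothly, then $u$ is smooth up to $t=0$.

(b) Every $u_0\in C^0(M)$ is the initial value of a solution on $M\times[0,\infty[$, which can be taken smooth up to $t=0$ if $u_0$ is smooth.
\end{prop}

\begin{proof}
(a) Apply the height estimate to $\pm u^j-\sup_U|u^j(\cdot,0)|$. It shows that the $u^j$, for large $j$, are uniformly bounded on any given compact subset of $M\times[0,\infty[$. Lemmas \ref{interior} and \ref{pde} then bound all their derivatives locally for $t>0$, and up to $t=0$ in the smooth case. A diagonal subsequence converges to a function $u$ satisfying \eqref{mcf}.

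Given $x_0$ and $\eps>0$, we have $|u^j(\cdot,0)-u_0(x_0)|\le\eps$ on a fixed neighbourhood of $x_0$ for large $j$. By Lemma \ref{balls}, $|u^j-u_0(x_0)|\le2\eps$ on a neighbourhood of $(x_0,0)$ independent of $j$. Hence $u$ takes the initial value $u_0$ continuously.

(b) Regard $B_{j+1}$ as a subset of a compact manifold. Apply Lemma \ref{closed} there, with $f=0$, to a smooth initial value which is within $1/j$ of $u_0$ on $B_j$, and equal to $u_0$ on $B_j$ if $u_0$ is smooth. Then use (a).
\end{proof}

Theorem \ref{hest} and Proposition \ref{compact} give the main result.

\begin{teor}\label{main}
Let $M$ be a complete Riemannian manifold and $\p$ a positive smooth function on $M$ satisfying \eqref{V}. For every continuous $u_0:M\to\re$ there is a MCF $M_t$ in $M\times_\p\re$, defined for $t\in[0,\infty[$, which starts from the graph of $u_0$ and is a smooth graph over all of $M$ for every $t>0$. If $u_0$ is smooth, the flow can be taken smooth up to $t=0$.
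\end{teor}

\begin{coro}\label{ricci}
Let $M$ be complete, and let $G\ge1$ be a nondecreasing function with $\int^\infty dr/G=\infty$. If $\oRic(X,X)\ge-G(r)^2$ for all unit vectors $X$ tangent to $M$, then the conclusion of Theorem \ref{main} holds.
\end{coro}

\begin{proof}
For such $X$, $\oRic(X,X)=\widehat{Ric}(X,X)-\tN^2\p(X,X)/\p$. In polar coordinates inside the cut locus of $o$, write $\p\,dx=J\,dr\,d\theta$ and $h=\partial_r\log J=\tD r+\partial_r\log\p$. The Riccati equation gives
$$\partial_rh=-|\tN^2r|^2-(\partial_r\log\p)^2-\oRic(\partial_r,\partial_r)\le-\frac{h^2}n+G^2 .$$
So $h\le C+\sqrt n\,G(r)$ outside a small ball about $o$. Then $\log(2+V(R))\le C'R\,G(R)$ for $R\ge1$, and \eqref{V} follows.
\end{proof}

\begin{nota}
The hypotheses of \cite{BM} and of \cite{OLS} give those of the corollary with $G$ constant. Unlike a curvature bound, \eqref{V} is preserved when $\tg$ and $\p$ are replaced by any smooth metric and function comparable to them up to constant factors.
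\end{nota}

\section{Non-existence of solution and optimality}\label{NE}

Here $M=\re^n$ with a smooth rotationally symmetric metric $dr^2+\xi(r)^2d\theta^2$, and $\p=\p(r)$. For $n=1$ this means that $\p$ is even. Put $S=\p\,\xi^{n-1}$ and $h=S'/S$. The vertical cylinders over the spheres about $o$ move under MCF by $\dot r=-h(r)$. Steep graphs follow such cylinders (compare \cite{SS}), and the next theorem says that (A) holds exactly when the cylinders cannot arrive from infinity in finite time.

\begin{teor}\label{model}
In this situation the following are equivalent.
\begin{itemize}
\item[(i)] $\int_a^\infty dr/h_+=\infty$ for every $a>0$, where $h_+=\max\{h,0\}$ and $1/0=\infty$.
\item[(ii)] Every continuous $u_0$ is the initial value of a solution on $M\times[0,\infty[$.
\item[(iii)] Every smooth $u_0$ is the initial value of a solution on $M\times[0,T]$ for some $T>0$.
\end{itemize}
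\end{teor}

\begin{proof}
For radial $w$, $Qw=hw_r+(w_{rr}+w_r\p'/\p)/v^2$. If $w=-\log F$ with $F=F(r,t)>0$, this gives
\begin{equation}\label{logF}
Qw-w_t=\frac{F_t-hF_r}{F}+\frac{F_r^2-FF_{rr}-FF_r\,\p'/\p}{F^2+\p^2F_r^2}.
\end{equation}
The last term is bounded on any compact subset of $\{r>0\}$ on which $F$ is smooth and $F$, $F_r$ have no common zero.

(i)$\Rightarrow$(ii). Let $K\subset B_a$ and $T>0$. The positive function $\tilde h=\frac12(h+\sqrt{h^2+\eps^2})$ decreases to $h_+$ as $\eps\to0$, so we can fix $\eps$ with $\int_a^\infty dr/\tilde h>T+1$. Let $\tau$ be a smooth function on $M$ which equals $\int_a^rdr/\tilde h$ for $r\ge a$ and is nonpositive on $B_a$. Put $F=T+1-t-\tau$. The set $\{F\ge0\}\subset M\times[0,T]$ is compact, $F\ge1$ on $\overline B_a\times[0,T]$, and for $r\ge a$ we have $F_r\neq0$ and $F_t-hF_r\le0$. By \eqref{logF}, for large $C$ the function $-\log F+Ct+\log\max F$ is a nonnegative supersolution on $\{F>0\}$. It tends to $+\infty$ as $F\to0$. Comparison with it gives the local height estimate, and Proposition \ref{compact} gives (ii).

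(ii)$\Rightarrow$(iii) is clear.

(iii)$\Rightarrow$(i). Suppose $\int_a^\infty dr/h_+<\infty$. As $h$ is smooth, it is positive on $[a,\infty[$. On $\{r\ge a\}$ define
$$\tau(r)=\int_r^\infty\frac{dr}h,\qquad T_0=\frac{\tau(a)}2,\qquad\eps_j=3^{-j}T_0,\qquad F_j=1-\Big(\frac{\tau-t}{\eps_j}-2\Big)^2\quad(j\ge1).$$
The set $\{F_j\ge0,\ 0\le t\le T_0\}$, on which $\eps_j\le\tau-t\le3\eps_j$, is compact. Moreover $\partial_tF_j=h\,\partial_rF_j$, and $\partial_rF_j\ne0$ where $F_j=0$. Since $Q$ is odd, \eqref{logF} gives $C_j>0$ such that
$$w_j=j+C_j(T_0-t)+\log F_j$$
is a subsolution where $F_j>0$ and $t\le T_0$.

The compact shells $\{\eps_j\le\tau\le3\eps_j\}$ form a locally finite family in $M$. So there is a smooth $u_0$ which is at least $j+C_jT_0$ on the $j$-th shell, for every $j$. Let $u$ be any solution on $M\times[0,T]$, $0<T\le T_0$, with this initial value. By comparison $u\ge w_j$, and so $u(\cdot,T)\ge j$ on the sphere $\{\tau=T+2\eps_j\}$. These spheres converge to the sphere $\{\tau=T\}$, which contradicts the continuity of $u$.
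\end{proof}

For example, over the flat $\re^n$ with $\p=\exp\big((1+r^2)^{p/2}\big)$, statement (A) is true if and only if $p\le2$.

\begin{teor}\label{sharp}
Let $\mathcal V:[1,\infty[\,\to\,]0,\infty[$ be nondecreasing, with $\int_1^\infty R\,dR/\log(2+\mathcal V(R))<\infty$. For every $n\ge1$ there are a complete $n$-manifold $M$ with a pole and a function $\p$, with $V(R)\le\mathcal V(R)$ for large $R$, and a smooth $u_0$ which is not the initial value of a solution on $M\times[0,T]$ for any $T>0$. One may take $M$ to be the flat $\re^n$ or, if $n\ge2$, one may take $\p=1$.
\end{teor}

\begin{proof}
Put $f=\log(2+\mathcal V)$, so that $\sum_j4^j/f(2^j)<\infty$. The function $h_0(r)=\inf_{R\ge r}f(R)/R$ is nondecreasing, and
$$\int_1^\infty\frac{dr}{h_0}\le\sum_{k\ge0}\frac{2^k}{h_0(2^k)}\le\sum_{k\ge0}2^k\sum_{j\ge k}\frac{2^{j+1}}{f(2^j)}\le4\sum_{j\ge0}\frac{4^j}{f(2^j)}<\infty .$$
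In particular $f(R)/R\to\infty$. By convolution, choose a smooth $h$ on $[2,\infty[$ with $h_0(r-1)\le2h(r)\le h_0(r)$. Take $\xi=r$ or $\p=1$, and choose the other function so that $S(r)=\exp\int_2^rh$ for $r\ge3$. For large $R$,
$$V(R)\le CR\,e^{Rh_0(R)/2}\le CR\,e^{f(R)/2}\le\mathcal V(R).$$
Since $\int^\infty dr/h<\infty$, Theorem \ref{model} provides $u_0$.
\end{proof}

\section{Non-uniqueness in the Euclidean space}\label{NU}

Now $M=\re^2$, with coordinates $(x,y)$, and $\p=1$. Then $Qu=a^{ij}(Du)u_{ij}$, where $a(p)=I-p\otimes p/(1+|p|^2)$. Throughout this section $\eta=ye^x$.

\begin{teor}\label{nonu}
For every sufficiently large $\lambda$, equation \eqref{mcf} has two solutions in $C^\infty(\re^2\times[0,\infty[)$ with the initial value
$$u_0(x,y)=10\,\lambda\,\log(1+e^x)\,\frac{\eta\,(\eta^2-30)}{(1+\eta^2)^{3/2}},$$
which differ at every small positive time. Regarded as functions on $\re^n$, they show that uniqueness fails for every $n\ge2$.
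\end{teor}

The graph of $u_0$ has a thin ridge and a thin valley, side by side along the positive $x$-axis. It is known that a plane cusp of finite area can close up from infinity under curve shortening flow (see \cite[Remark 1.2]{Pe}). We shall construct a solution in which the valley is filled from infinity in this way. It is not odd in $y$, although $u_0$ is.

\subsection{The region occupied by the barrier}

Where $Df\ne0$, let $\Pi$ be the orthogonal projection onto $Df^\perp$, and put $\mathcal Lf=f_t-\Pi^{ij}f_{ij}$. Explicitly,
$$\Pi^{ij}f_{ij}=\frac{f_{xx}f_y^2-2f_{xy}f_xf_y+f_{yy}f_x^2}{|Df|^2}.$$
For $0<t\le T\le1/100$ define $\tau=t/200$, $\gamma=1/(1+e^x)$, $\rho=\gamma+t$, and
$$f_0=\frac{\eta+5}{1+\tau e^x}-t,\quad f_1=\eta-6-10t,\quad f_2=-\eta-1-10t,\quad f_3=\eta^2+\frac{x+\log\tau}{\tau},$$
$$G=\max\{f_1,f_2,f_3\},\qquad F=\min\{f_0,G\}.$$
The set $\{G\le0\}$ is a finger whose tip comes in from $x=+\infty$. As $t\to0$, $f_3\to-\infty$ locally uniformly. So $F$ extends continuously to $t=0$, and
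\begin{equation}\label{F0}
F(\cdot,0)>0\iff\eta\in\,]-5,-1[\ \cup\ ]6,\infty[ .
\end{equation}
Observe also that
\begin{equation}\label{G1}
G\le1\ \Longrightarrow\ -2.1\le\eta\le7.1\ \text{ and }\ \tau e^x\le e^\tau\le1.01\ \Longrightarrow\ f_0>1 .
\end{equation}

\begin{lema}\label{pieces}
There are $T\in\,]0,1/100]$ and $C$ such that, for $0<t\le T$,
\begin{equation}\label{tame}
\mathcal Lf_i\le-1,\qquad0<|Df_i|\le C/\rho,\qquad|D^2f_i|\le C|Df_i|/\rho .
\end{equation}
This holds for $i=0$ where $0<f_0<1$, and for $i=1,2,3$ where $0<f_i=G<1$.
\end{lema}

\begin{proof}
Note that $\rho\le2$.

For $i=0$, put $\theta=f_0+t=(y+5e^{-x})/(e^{-x}+\tau)\in\,]0,2[$ and $\kappa=1/(1+\tau e^x)$. Then
$$\theta_y=\frac1{e^{-x}+\tau},\quad\theta_x=-(5-\theta)\kappa,\quad\theta_{yy}=0,\quad\theta_{xy}=\kappa\theta_y,\quad\theta_{xx}=(2\kappa-1)\theta_x .$$
Hence $\Pi^{ij}\theta_{ij}=-\theta_x\theta_y^2/|D\theta|^2\ge0$. Since $\theta_t\le0$, we get $\mathcal Lf_0\le-1$. Moreover $0<\theta_y\le200/\rho$, $|\theta_x|\le5$ and $|D^2\theta|\le2|D\theta|$.

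For $i=1,2$, we have $D\eta=(\eta,e^x)$, $\eta_{xx}=\eta$, $\eta_{xy}=e^x$ and $\eta_{yy}=0$. By \eqref{G1},
$$|\mathcal L\eta|=\frac{|\eta|\,e^{2x}}{\eta^2+e^{2x}}\le7.1,$$
so $\mathcal Lf_i\le-1$. Also $|D^2\eta|\le2|D\eta|$. Finally $\rho e^x\le1+te^x\le203$, which gives $|D\eta|\le C/\rho$.

For $i=3$, \eqref{G1} and $0<f_3<1$ give $|x+\log\tau|\le51\tau$. Thus $\tau e^x=1+O(\tau)$, and $\rho$ is comparable to $\tau$. Differentiating,
$$\tau Df_3=(1,2\eta)+O(\tau),\quad\tau^2D^2f_3=\begin{pmatrix}0&0\\0&2\end{pmatrix}+O(\tau),\quad\tau^2\partial_tf_3=\frac1{200}+O(\tau).$$
Therefore
$$\tau^2\mathcal Lf_3=\frac1{200}-\frac2{1+4\eta^2}+O(\tau)\le\frac1{200}-\frac2{203}+O(\tau),$$
and \eqref{tame} holds if $T$ is small.
\end{proof}

\subsection{The subsolution}

Fix a smooth nondecreasing $\ell:\,]0,\infty[\,\to\,]-\infty,0]$ which equals $\log$ near $0$ and vanishes on $[1,\infty[$. Then $|\ell''|\le C(1+\ell'^2)$. For $\lambda\ge1$ define, on $\re^2\times[0,T]$,
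$$b=-\lambda\log(\gamma+\lambda^2t),\qquad w=\begin{cases}\rho\,\ell(F)+b&\text{where }F>0,\\-\infty&\text{elsewhere.}\end{cases}$$
The function $w$ is continuous with values in $[-\infty,\infty[$, and $w\le b$.

\begin{lema}\label{sub}
Let $\lambda$ be large. Near each point with $t>0$ and $F>0$ there is a smooth function $\omega\le w$ such that, at that point, $\omega=w$ and $\omega_t\le Q\omega$.
\end{lema}

\begin{proof}
If $f_0\le1$ at the point, then $G>1$ nearby by \eqref{G1}, so $\ell(F)=\ell(f_0)$ nearby; take $f=f_0$. Otherwise $\ell(F)=\ell(G)$ nearby; take $f=f_i$, with $i\in\{1,2,3\}$ such that $f_i=G$ at the point. In both cases $\omega=\rho\,\ell(f)+b$ touches $w$ from below. We claim that, at the point,
\begin{equation}\label{err}
\omega_t-Q\omega\le b_t+|b_{xx}|+C(1+b_x^2)/\rho,
\end{equation}
where, here and below, the constants do not depend on $\lambda$.

If $f\ge1$ this is clear, because $\ell$, $\ell'$ and $\ell''$ vanish at $f$. Let $0<f<1$, so that \eqref{tame} holds. Write
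$$D\omega=P+q,\qquad P=\rho\,\ell'Df,\qquad q=\ell\,D\rho+Db,\qquad m=1+|q|,\qquad a=a(D\omega).$$
As $\rho_t=1$,
\begin{multline}\label{expand}
\omega_t-Q\omega=b_t+\ell+\rho\ell'\mathcal Lf+\rho\ell'(\Pi-a)^{ij}f_{ij}\\
-\rho\ell''a(Df,Df)-2\ell'a(Df,D\rho)-a^{11}(\ell\rho_{xx}+b_{xx}).
\end{multline}
We use two elementary inequalities:
\begin{equation}\label{two}
a(P,P)\le m^2,\qquad|P|\,|\Pi-a|\le4m .
\end{equation}
The first follows from $a(D\omega,D\omega)\le1$ and $0\le a\le I$. For the second, assume $P\ne0$ and let $X=(D\omega,1)$, $Y=(P,0)\in\re^3$. Then $a$ and $\Pi$ are the upper left $2\times2$ blocks of the projections onto $X^\perp$ and $Y^\perp$, and
$$\Big|\frac X{|X|}-\frac Y{|Y|}\Big|\le\frac{2|X-Y|}{|Y|}\le\frac{2m}{|P|}.$$

Since $|\gamma'|,|\gamma''|\le\gamma$, we have $|D\rho|,|\rho_{xx}|\le\rho$. By \eqref{tame} and \eqref{two}, the last four terms of \eqref{expand} are at most, respectively,
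$$Cm/\rho,\qquad C\rho|Df|^2+Ca(P,P)/\rho\le C'm^2/\rho,\qquad2m,\qquad\rho|\ell|+|b_{xx}| .$$
Moreover $\ell\le0$, $\rho\ell'\mathcal Lf\le-\rho\ell'$, $\rho\le2$ and $m^2\le3(1+\rho^2\ell^2+b_x^2)$. Hence
$$\omega_t-Q\omega\le b_t+|b_{xx}|+C(1+b_x^2)/\rho+\rho\,(C\ell^2-\ell').$$
The function $C\ell^2-\ell'$ is bounded above on $]0,1]$, because $\ell=\log$ near $0$. This proves \eqref{err}.

Finally, let $k=\gamma/(\gamma+\lambda^2t)\le1$. Then $|b_x|\le\lambda k$, $|b_{xx}|\le2\lambda k$ and
$$-b_t=\frac{\lambda^3}{\gamma+\lambda^2t}\ge\max\Big\{\frac\lambda\rho,\frac{\lambda^3k}\rho\Big\}\ge\frac\lambda2\cdot\frac{1+\lambda^2k}{\rho}.$$
So \eqref{err} gives $\omega_t-Q\omega\le(C_1-\lambda/2)(1+\lambda^2k)/\rho$, with $C_1$ independent of $\lambda$. It suffices to take $\lambda\ge2C_1$.
\end{proof}

It follows that the comparison principle applies to $w$: if $w-u-\eps t$ has a finite maximum at a point with $t>0$, then $\omega-u-\eps t$ has a local maximum there.

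\begin{proof}[Proof of Theorem \ref{nonu}]
For $\eta\in[-5,-1]\cup[6,\infty[$, the number $\eta(\eta^2-30)(1+\eta^2)^{-3/2}$ is at least $\frac1{\sqrt2}\cdot\frac6{37}>\frac1{10}$. Since $b(x,0)=\lambda\log(1+e^x)$, \eqref{F0} gives $u_0\ge w(\cdot,0)$.

Choose smooth functions $u_0^j\ge u_0$ on $\re^2$ with $u_0^j=u_0$ on $B_j$ and
$$u_0^j\ge1+\max_{\overline B_{j+2}\times[0,T]}b\qquad\text{on }B_{j+3}\setminus B_{j+1}.$$
Let $u^j$ be smooth solutions on $\re^2\times[0,\infty[$ with these initial values, given by Theorem \ref{main}. Apply Lemma \ref{balls} to $-u^j$, with $\eps=1$, with $K$ a point of $\partial B_{j+2}$ and $U$ the unit disc about it. By translation invariance $t_*$ is an absolute constant. With $T'=\min\{T,t_*\}$ we obtain $u^j\ge b\ge w$ on $\partial B_{j+2}\times[0,T']$. By comparison, $u^j\ge w$ on $B_{j+2}\times[0,T']$.

By Proposition \ref{compact}(a), a subsequence converges to a solution $u\in C^\infty(\re^2\times[0,\infty[)$ with $u(\cdot,0)=u_0$, and $u\ge w$ for $t\le T'$. At $y=0$, $x=\log(2/\tau)$, we have $f_0=5/3-t>1$, $f_3=\tau^{-1}\log2>1$ and $\gamma\le t$. Therefore
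$$u\big(\log(400/t),0,t\big)\ge-\lambda\log\big((1+\lambda^2)t\big)>0$$
for all small $t>0$. Since $u_0$ is odd in $y$, the function $-u(x,-y,t)$ is another smooth solution with initial value $u_0$, and it is negative at these points.
\end{proof}

\end{document}
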